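\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\newtheorem{propositionA}[theoremA]{Proposition}
\newtheorem{lemmaA}[theoremA]{Lemma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title{The Lorentzian completeness problem on closed three-manifolds}
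\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a closed manifold that carries Lorentzian metrics, we ask whether one of them is geodesically complete. We prove: (1) an existence theorem, stating that on a closed orientable three-manifold every homotopy class of time-orientable Lorentzian metrics contains a smooth complete metric; (2) that this metric can be taken with positive definite Ricci tensor, and with all its conformal multiples complete; (3) a topological obstruction, showing that a fibration of a closed hyperbolic three-manifold over the circle is never spacelike for a complete metric.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $M$ be a closed connected manifold. All of its Riemannian metrics are geodesically complete. For a Lorentzian metric this fails, because the velocity of a geodesic may blow up in finite affine time. The Clifton--Pohl torus is the classical example; see the surveys \cite{CS,Sa}. The failure cannot be repaired by a conformal change, since null completeness is a conformal invariant of compact manifolds; see \cite{Sa} and the example in \cite{MN}. We are interested in how much completeness restricts the topology of $M$.

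The known sources of complete metrics are rigid. Completeness follows from a timelike conformal Killing field, by work of Y. Kamishima and of A. Romero and M. S\'anchez, \cite{Ka,RS}. It follows from constant curvature, by Y. Carri\`ere and B. Klingler, \cite{Ca,Kl}, and from a parallel null vector field, by T. Leistner and D. Schliebner and by L. Mehidi and A. Zeghib, \cite{LS,MZ}. Metrics with periodic null geodesics were studied by V. Guillemin and S. Suhr, \cite{Gu2,Su}. In dimension three all these examples live, up to finite covers, on Seifert manifolds and torus bundles. We are not aware of an earlier complete Lorentzian metric on any closed hyperbolic three-manifold.

In dimension two there is a real restriction. By work of Y. Carri\`ere and L. Rozoy and of P. Mounoud, \cite{CR,Mo}, the null foliations of a complete torus are topologically linear. Hence most homotopy classes of Lorentzian metrics on the torus contain no complete metric.

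\begin{definition}
Two Lorentzian metrics on $M$ are \emph{homotopic} if they are joined by a path of Lorentzian metrics. A metric is \emph{complete} if all its geodesics, of every causal type, are defined on $\R$.
\end{definition}

\begin{problem}[completeness]\label{pb1}
Does every closed three-manifold admit a complete Lorentzian metric? Is there one in each homotopy class?
\end{problem}

\begin{problem}[constraints]\label{pb2}
Can a complete metric be required to satisfy an energy condition, or to make a given fibration spacelike?
\end{problem}

Our plan resembles the solution of the Riemannian extension problem by S. Pigola and G. Veronelli, \cite{PV}. They start from a rough metric on a manifold of arbitrary topology, project it with small distortion onto a complete model, pull completeness back along the projection, and remove the remaining defect by a deformation. Here the projection and the conformal factor both live on the bundle of null directions, and the model is a Reeb flow. The analysis has to be different from theirs. A small distortion can accumulate along a recurrent null geodesic, so we must make the distortion vanish exactly.\smallskip

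\noindent - In Part 1 we answer Problem \ref{pb1} affirmatively for orientable manifolds and time-orientable metrics. The metrics we construct satisfy the strong energy condition strictly.\smallskip

\noindent - In Part 2 we show that the second half of Problem \ref{pb2} has a negative answer. As in the second part of \cite{PV}, the obstruction is exponential growth in the fundamental group.

\part{Existence of complete Lorentzian metrics}

The main result says that, in dimension three, completeness imposes no condition on an orientable manifold.

\begin{theoremA}\label{thA}
Let $M$ be a closed orientable three-manifold. Every time-orientable Lorentzian metric on $M$ is homotopic to a $C^\infty$ metric $g$ such that:
\begin{enumerate}
\item[(a)] $g$ is complete, and so is every metric conformal to $g$;
\item[(b)] each null geodesic has bounded velocity with respect to any Riemannian metric on $M$;
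\item[(c)] $\ric_g$ is positive definite.
\end{enumerate}
\end{theoremA}

Since closed orientable three-manifolds are parallelizable, we obtain

\begin{corollaryA}
Every closed orientable three-manifold admits a smooth geodesically complete Lorentzian metric.
\end{corollaryA}

Several ingredients have precedents. Our approximate projection is a version of the normal form describing sub-Riemannian geodesics as helices around Reeb orbits, \cite{Me,CHT}. The use of Nash--Moser iteration to prescribe a geodesic flow goes back to Guillemin, \cite{Gu1}; see also \cite{ABB}, and \cite{Gu2} for the linearized theory of periodic null flows. The iteration follows \cite{SR}, with an approximate inverse as in \cite{Ze}. The key estimate is a weighted $L^2$ estimate in the manner of \cite{Ho}, on a Lorentzian analogue of the twistor spaces of \cite{Le,BP}. Carleman estimates for Riemannian geodesic flows appear in \cite{PS}, and our regularity argument is modelled on \cite{KN}.

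\section{The projection-deformation construction}

The homotopy class of a time-orientable metric is determined by that of any cooriented spacelike plane field. Indeed, the metrics for which a given plane field is spacelike form a contractible space. By the Lutz--Martinet theorem, \cite[Section 4.3]{Ge}, every cooriented plane field on $M$ is homotopic to the kernel of a contact form $\alpha$. We give $M$ a real analytic structure and, by approximation \cite{Gr}, take $\alpha$ analytic. It is then enough to find $g$ for which $\xi=\ker\alpha$ is spacelike.

\subsection{Preliminaries on the circle bundle of $\xi$}

Fix an analytic Euclidean metric and an orientation on $\xi$ with area form $-d\alpha$. Let $Y\to M$ be the unit circle bundle of $\xi$, let $V$ generate the positive rotations, and let $\varpi$ be an analytic connection form, $\varpi(V)=1$. Forms on $M$ are pulled back to $Y$ without change of notation. For $y\in Y$, let $y^\perp$ be $y$ rotated by $\pi/2$. Let $T^\circ,E^\circ,F^\circ$ be the vector fields on $Y$ whose values at $y$ are the horizontal lifts of the Reeb vector, of $y$ and of $y^\perp$. For a small parameter $\e>0$ consider the frame
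\[
(W_0,W_1,W_2,W_3)=(\e^2T^\circ,\ \e E^\circ,\ \e F^\circ,\ V)
\]
and its dual coframe $\tau=(\tau_0,\dots,\tau_3)$. We have $\alpha([E^\circ,F^\circ])=1$, and $\alpha$ vanishes on $[T^\circ,E^\circ]$ and $[T^\circ,F^\circ]$. So the structure functions of this frame are polynomials in $\e$ with analytic coefficients. At $\e=0$ the only nonzero brackets are
\begin{equation}\label{osc}
[W_1,W_2]=W_0,\qquad [W_3,W_1]=W_2,\qquad [W_3,W_2]=-W_1 .
\end{equation}
Vector fields and forms on $Y$ are always measured by their components in these frames. A family is said to be \emph{analytic of order $k$} if its components are $\e^k$ times analytic functions on $Y\times(-\e_0,\e_0)$, for some $\e_0>0$.

A function on $Y$ has a Fourier expansion $f=\sum_j f_j$, with $Vf_j=ijf_j$. It has \emph{degree at most $2$} if $f_j=0$ for $|j|>2$. Write $t=\coth r$, and put
\begin{equation}\label{weights}
a_j=\int_1^\infty e^{-2jr}(t^2-1)e^{-t}\,dt\quad (j\ge0),\qquad m_j=(a_0/a_{|j|})^{1/2}.
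\end{equation}
The numbers $a_j/a_0$ are the moments of a probability measure on $[0,1]$ whose support contains $1$. Hence $m_j$ increases with $|j|$, $m_j^{1/|j|}\to1$, and $m_{i+j}\le m_im_j$ by Chebyshev's integral inequality. Fix a rotation invariant Riemannian metric on $Y$, independent of $\e$. With its Sobolev spaces $H^s$, $s=0,1,\dots$, define
\[
\|f\|_s^2=\sum_j m_j^{2}\|f_j\|^2_{H^s},\qquad |f|_s^2=\sum_j m_j^{-2}\|f_j\|^2_{H^s}.
\]
Let $\cE_s=\{f:\|f\|_s<\infty\}$ and $\cE_\infty=\bigcap_s\cE_s$. Both families of norms satisfy the usual interpolation inequalities. Constants $C,C_s,\dots$ never depend on $\e$ unless this is indicated.

\begin{lemma}\label{spaces}
\begin{enumerate}
\item[(a)] Analytic functions belong to $\cE_\infty$. Their norms are bounded in terms of their supremum on a fixed complex neighborhood of $Y$.
\item[(b)] We have
\[
\|f^1\cdots f^k\|_s\le C_sk^s\sum_i\|f^i\|_s\prod_{l\ne i}\big(C\|f^l\|_4\big).
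\]
If $G(y,\e,p)$ is analytic near $Y\times\{0\}\times\{0\}$, then, for small $\e$ and on a ball of $\cE_4$ independent of $s$, the map $f\mapsto G(\cdot,\e,f)$ is smooth and satisfies $\|G(\cdot,\e,f)\|_s\le C_s(1+\|f\|_s)$ for $s\geq4$.
\item[(c)] There are real operators $S_\rho$, $\rho\ge1$, commuting with rotations, such that for $s\le s'$
\[
\|S_\rho f\|_{s'}\le C\rho^{s'-s}\|f\|_s,\qquad \|f-S_\rho f\|_{s}\le C\rho^{s-s'}\|f\|_{s'}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) the Fourier components decay exponentially in every $H^s$. For (b), apply the Moser product inequality in $H^s$ to each product of Fourier components. Then use $m_{i+j}\le m_im_j$, Young's inequality for sequences, and
\[
\sum_j m_j\|f_j\|_{L^\infty}\le C\sum_j m_j(1+|j|)^{-1}\|f_j\|_{H^4}\le C\|f\|_4 .
\]
The claim on $G$ follows by expanding it in powers of $p$. For (c), take spectral cut-offs of the Laplacian of $Y$.
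\end{proof}

\subsection{The proof of Theorem \ref{thA}}\label{sec-proof}

Let $A$ be a small section of $\operatorname{End}(\R\oplus\xi)$. We identify it with its matrix in the basis $(1,0),(0,y),(0,y^\perp)$, which is a function on $Y$ of degree at most $2$. Let $\mathrm{pr}:TM\to\xi$ be the projection along the Reeb field, and set
\begin{gather*}
\sigma=(\sigma^0,\sigma')=(\mathrm{Id}+A)\circ(\e^{-2}\alpha,\ \e^{-1}\mathrm{pr}):TM\to\R\oplus\xi,\\
g=-(\sigma^0)^2+|\sigma'|^2,\qquad \theta_y=\sigma^0+\langle y,\sigma'\rangle .
\end{gather*}
Then $g$ is a Lorentzian metric for which $\xi$ is spacelike, and $\theta$ is a $1$-form on $Y$. The map $(y,\lambda)\mapsto\lambda\theta_y$ identifies $Y\times(\R\setminus\{0\})$ with the set of nonzero null covectors, and $\lambda\theta$ with the tautological form.

Let $T,F,N$ be the horizontal lifts to $Y$ of $\sigma^{-1}(1,0)$, $\sigma^{-1}(0,y^\perp)$ and $\sigma^{-1}(-1,y)$. Then
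\begin{gather*}
\theta(T)=1,\qquad \theta(F)=\theta(N)=\theta(V)=0,\\
d\theta(V,F)=1,\qquad d\theta(V,T)=d\theta(V,N)=0.
\end{gather*}
Consequently, the vector field $X=N+\gamma V$, with $\gamma=-d\theta(N,F)$, satisfies
\begin{equation}\label{char}
\theta(X)=0,\qquad \iota_Xd\theta=-\mu\theta,\qquad\text{where }\mu=d\theta(T,N).
\end{equation}
The kernel of $d(\lambda\theta)$ is therefore spanned by $X+\mu\lambda\partial_\lambda$. In other words, the orbits of $X$ are the null geodesics, and $\mu$ is the logarithmic growth rate of their velocity.

On horizontal vectors $d\theta$ is affine in $y$, and so are $N\wedge F$ and $T\wedge N$. Thus $\gamma$ and $\mu$ have degree at most $2$. By \eqref{osc}, $\gamma=1$ and $\mu=0$ when $\e=0$ and $A=0$.

Our model is the form
\[
\Theta=\tau_0+\tfrac12\tau_3=\e^{-2}\alpha+\tfrac12\varpi .
\]
Since $d\Theta$ comes from the three-manifold $M$, we have $d\Theta\wedge d\Theta=0$. For $p\in\R^4$ let $G(y,p)$ be the time-one image of $y$ under the flow of $\sum p_iW_i$. For $z:Y\to\R^4$ put $\Phi_z(y)=G(y,z(y))$. The unknown is $x=(z,f,A)$, where $f$ is a real function on $Y$. We want to annihilate the $1$-form
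\[
\Psi(x)=\Phi_z^*\Theta-e^f\theta
\]
at some $x$ near $x^*=(z^*,0,0)$, where $z^*=(0,0,1,0)$.

Theorem \ref{thA} is a consequence of the next three lemmas. Part (c) will be read off from \eqref{ricci} below.

\begin{lemmaA}\label{lemC}
For every $k\geq 1$ there is a family $x_{(k)}$ such that $x_{(k)}-x^*$ is analytic of order $1$ and $\Psi(x_{(k)})$ is analytic of order $k$.
\end{lemmaA}

\begin{lemmaA}\label{lemD}
If $\Psi(x)=0$, then $g$ satisfies (a) and (b) of Theorem \ref{thA}.
\end{lemmaA}

\begin{lemmaA}\label{lemE}
For every sufficiently small $\e>0$ there is $x\in\cE_\infty$ with $\Psi(x)=0$ and $\|x-x^*\|_9\le C\e$.
\end{lemmaA}

\begin{proof}[Proof of Lemma \ref{lemC}]
\textit{Step 1: the case $k=1$.} Write $G^*\tau=P\tau+Q\,dp$. The matrices $P,Q$ are obtained by solving linear differential equations along the flow, whose coefficients are given by the structure functions. So they are analytic in $(y,\e,p)$, including at $\e=0$. It follows that the components of $\Psi(x)$ are analytic functions of $(y,\e,z,f,A)$, and are affine in the derivatives $W_iz$.

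At $\e=0$ and $p=z^*$ the matrix $Q$ is unipotent, because $\operatorname{ad}W_2$ is nilpotent in \eqref{osc}. Hence $Q$ is invertible nearby. Also by \eqref{osc}, the Lie derivative along $W_2$ acts at $\e=0$ by $\tau_0\mapsto\tau_1\mapsto-\tau_3\mapsto0$. Therefore, at $\e=0$,
\[
\Phi_{z^*}^*\Theta=\big(\tau_0+\tau_1-\tfrac12\tau_3\big)+\tfrac12\tau_3=\tau_0+\tau_1=\theta ,
\]
and we can take $x_{(1)}=x^*$.\smallskip

\noindent\textit{Step 2: the linearized equation.} Given $x$ and a vector field $Z$ on $Y$, put
\begin{equation}\label{zdot}
\dot z=Z(z)+Q^{-1}P\,\tau(Z).
\end{equation}
The corresponding variation of $\Phi_z$ is $d\Phi_z(Z)$, so that of $\Phi_z^*\Theta$ is the Lie derivative $\cL_Z\Phi_z^*\Theta$. Let $v=(\dot z,\dot f,\dot A)$, and let $\dot\theta$ be the variation of $\theta$ produced by $\dot A$. With $\eta=-e^{-f}\Psi(x)$ we find
\begin{equation}\label{lin}
\Psi(x)+\Psi'(x)v=\cL_Z\Psi(x)+e^f\big(\cL_Z\theta+(Zf-\dot f)\theta-\dot\theta-\eta\big).
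\end{equation}
Take $Z=uT+aV+bF$, so that $\cL_Z\theta=du+\iota_Zd\theta$. The last bracket in \eqref{lin} vanishes on $V$, $F$ and $T$ if we choose
\begin{equation}\label{alg}
\begin{aligned}
b&=Vu-\eta(V),\\
a&=\eta(F)+\dot\theta(F)-Fu-u\,d\theta(T,F),\\
\dot f&=Tu+d\theta(Z,T)+Zf-\dot\theta(T)-\eta(T).
\end{aligned}
\end{equation}
By \eqref{char}, its value on the remaining vector $X$ is
\begin{equation}\label{transport}
(X+\mu)u-\dot\theta(X)-\eta(X).
\end{eq uation}
If $\dot A=\Gamma(\mathrm{Id}+A)$, then $\dot\theta(X)=\langle(1,y),\Gamma(-1,y)\rangle$ for the Euclidean product of $\R\oplus\xi$. Every real function of degree at most $2$ has this form. We fix an analytic linear bundle map that assigns such a $\Gamma$ to the function.\smallskip

\noindent\textit{Step 3: the induction.} Let $x=x_{(k)}$. Choose $\dot\theta(X)$ to be minus the fib mean of $\eta(X)$, and let $u$ be the function of zero fibre mean with $Vu=\eta(X)+\dot\theta(X)$. Define $Z$ and $v$ by \eqref{alg} and \eqref{zdot}. These are analytic of order $k$.

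The fields $W_0,W_1,W_2$ carry a factor $\e$, while $\gamma-1$ and $\mu$ are of order $1$. So \eqref{transport} is of order $k+1$. The term $\cL_Z\Psi(x)$ and the quadratic Taylor remainder of $\Psi$ are of order $2k$. Thus $x_{(k+1)}=x_{(k)}+v$ has the required properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemD}]
Let $\beta=e^f\theta=\Phi_z^*\Theta$. Then $d\beta\wedge d\beta=0$, and \eqref{char} gives $\iota_Xd\beta=(Xf-\mu)\beta$. Hence
\[
0=\iota_X(d\beta\wedge d\beta)=2(Xf-\mu)\,\beta\wedge d\beta .
\]
Since $\beta\wedge d\beta$ is nonzero on $(T,V,F)$, we get $Xf=\mu$. Therefore the function $\cI=|\lambda|e^{-f}$ on the null cone is constant along null geodesics. This proves (b).

Extend $\cI$ to a smooth positive function on $T^*M\setminus0$, homogeneous of degree one. Let $H$ be the geodesic Hamiltonian of any metric conformal to $g$. Its null bicharacteristics are those of $g$, up to parametrization. So the Poisson bracket $\{H,\cI\}$ vanishes on the regular level set $\{H=0\}$. As it is homogeneous of degree two and $M$ is compact,
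\begin{equation}\label{bracket}
|\{H,\cI\}|\le C_H|H| .
\end{equation}
Along any geodesic $H$ is constant, so $\cI$ grows at most linearly in the affine parameter. The velocity thus stays in a compact set on bounded intervals, and the geodesic is complete.
\end{proof}

Lemma \ref{lemE} requires solving \eqref{transport} exactly. This is done by the following result, which is proved in Section \ref{sec-transport}.

\begin{propositionA}\label{propF}
There is $\delta>0$ with the following property. Let $0<\e\le\delta$, and let $A$ be smooth with $\|A\|_{C^2}\le\delta$. For every real $q\in\cE_\infty$ there is a real $u\in\cE_\infty$ such that $(X+\mu)u-q$ has degree at most $2$ and, for all $s\geq 0$,
\[
\|u\|_s\le C_s\,\e^{-2s}\big(\|q\|_s+\|A\|_{C^{s+2}}\|q\|_0\big).
\]
\end{propositionA}

\begin{proof}[Proof of Lemma \ref{lemE}]
\textit{Step 1: an approximate inverse.} Let $\mathcal B$ be a fixed ball about $x^*$ in the norm $\|\cdot\|_9$, so small that Lemma \ref{spaces} and Proposition \ref{propF} apply on it. For $x\in\mathcal B\cap\cE_\infty$ we have $\|\Psi(x)\|_s\le C_s(1+\|x\|_{s+1})$ for $s\ge4$. Moreover $\Psi:\cE_6\to\cE_5$ has bounded first and second derivatives on $\mathcal B$.

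Apply Proposition \ref{propF} to $q=\eta(X)$. Choose $\dot A$ so that \eqref{transport} vanishes, and define $Z$ and $v$ by \eqref{alg} and \eqref{zdot}. Then \eqref{lin} gives
\begin{equation}\label{quad}
\|\Psi(x)+\Psi'(x)v\|_5=\|\cL_Z\Psi(x)\|_5\le C\|Z\|_6\|\Psi(x)\|_6 .
\end{equation}
The formulas for $Z$ and $v$ involve one derivative of $u$ and of $x$, and $\|A\|_{C^{s+3}}\le C_s\|x\|_{s+5}$. So Lemma \ref{spaces} yields, for $s\ge4$,
\[
\|v\|_s+\|Z\|_s\le C_s\e^{-2s-2}\big(\|\Psi(x)\|_{s+1}+(1+\|x\|_{s+5})\|\Psi(x)\|_5\big).
\]
In particular, with $K=C\e^{-76}$,
\begin{equation}\label{lowhigh}
\|v\|_4+\|Z\|_4\le K\|\Psi(x)\|_5,\qquad \|v\|_{37}+\|Z\|_{37}\le K(1+\|x\|_{42}).
\end{equation}

\noindent\textit{Step 2: the iteration.} Put $\rho_0=\e^{-160}$ and $\rho_{n+1}=\rho_n^{3/2}$. For small $\e$, every $\rho_n$ exceeds any given constant multiple of $K^2$. Start from $x_0=x_{(2000)}$ of Lemma \ref{lemC}, and set $x_{n+1}=x_n+S_{\rho_n}v_n$, where $v_n,Z_n$ are associated with $x_n$ by Step 1. We claim that
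\begin{equation}\label{ind}
x_n\in\mathcal B,\qquad \|\Psi(x_n)\|_5\le\rho_n^{-12},\qquad 1+\|x_n\|_{42}\le\rho_n^{12}.
\end{equation}
For $n=0$ this follows from Lemmas \ref{lemC} and \ref{spaces}(a). Assume it up to $n$, and write $\rho=\rho_n$. By \eqref{lowhigh} and Lemma \ref{spaces}(c),
\begin{gather*}
\|S_\rho v_n\|_9\le CK\rho^{-7}\le\rho^{-6},\qquad \|S_\rho v_n\|_{42}\le CK\rho^{17},\\
\|S_\rho v_n\|_6\le CK\rho^{-10},\qquad \|v_n-S_\rho v_n\|_6\le CK\rho^{-19}.
\end{gather*}
The first line gives the first and third parts of \eqref{ind} for $n+1$, because $\|x_0-x^*\|_9+\sum\rho_n^{-6}\le C\e$. Splitting $Z_n$ and $\Psi(x_n)$ by $S_\rho$ in the same way, we get $\|Z_n\|_6+\|\Psi(x_n)\|_6\le CK\rho^{-10}$. Taylor's formula and \eqref{quad} now give
\[
\|\Psi(x_{n+1})\|_5\le CK^2(\rho^{-20}+\rho^{-19})\le\rho^{-18}=\rho_{n+1}^{-12},
\]
and the claim is proved.\smallskip

\noindent\textit{Step 3: smoothness of the limit.} Fix $\e$ and $s\geq4$. By Step 1,
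\[
1+\|x_{n+1}\|_{s+5}\le C_{s,\e}\,\rho_n^5\,(1+\|x_n\|_{s+5}),
\]
and $C_{s,\e}\le\rho_n$ for large $n$. Hence $\|x_n\|_{s+5}$ and $\|v_n\|_s$ are $O(\rho_n^{12})$. Interpolating with $\|v_n\|_4\le K\rho_n^{-12}$ gives $\|v_n\|_{s'}=O(\rho_n^{-6})$ for $4\le s'\le 3+s/4$. Since $s$ is arbitrary, $x_n$ converges in every $\cE_{s'}$. The limit is the required solution.
\end{proof}

\section{The null transport equation}\label{sec-transport}

We prove Proposition \ref{propF} by duality. The formal $L^2(Y)$-adjoint of $X+\mu$ is
\[
\cY=-X+\nu,\qquad \nu=\mu-\operatorname{div}X .
\]
The function $\nu$ is $O(\delta)$ and has degree at most $2$, and both $X$ and $\cY$ shift Fourier modes by at most $2$. Let $\cW$ be the space of smooth finite sums $w=\sum_{j\ge3}w_j$.

\subsection{A weighted estimate}

\begin{lemma}\label{carleman}
If $\delta$ is small, there are constants $C$, $C_n$ and $\kappa_n\to0$ such that, for all $w\in\cW$ and all $n$,
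\[
|w|_0\le C|\cY w|_0,\qquad
\Big|\sum_{j\le n}w_j\Big|_1\le C_n\e^{-2}|\cY w|_0,\qquad
\Big|\sum_{j>n}w_j\Big|_0\le\kappa_n|\cY w|_0 .
\]
\end{lemma}

\begin{proof}
Multiplication by $\nu$ has norm $O(\delta)$ for $|\cdot|_0$, because $m_{j\pm2}\le m_2m_j$. So it suffices to prove the three inequalities with $X$ in place of $\cY$. In this proof $T=\sigma^{-1}(1,0)$ is regarded as a vector field on $M$.\smallskip

\noindent\textit{Step 1: the curvature.} Cover $M$ by finitely many fixed oriented orthonormal frames of $\xi$. Each of them gives an angle $\phi$ on $Y$ and, through $\sigma^{-1}$, a $g$-orthonormal frame $T,E_1,E_2$. The structure functions of this frame, and their first derivatives along it, differ by $O(\delta)$ from those of the Heisenberg frame, in which $[E_1,E_2]=T$ and $T$ is central.

In the Heisenberg case the Koszul formula gives
\begin{gather*}
\nabla_{E_1}T=\nabla_TE_1=\tfrac12E_2,\qquad \nabla_{E_2}T=\nabla_TE_2=-\tfrac12E_1,\\
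\nabla_{E_1}E_2=-\nabla_{E_2}E_1=\tfrac12T,
\end{gather*}
the other derivatives being zero. Thus $T$ is Killing and the Ricci tensor is $\frac12((\sigma^0)^2+|\sigma'|^2)$. In general, with errors measured in the frame,
\begin{equation}\label{ricci}
\ric=\tfrac12\big((\sigma^0)^2+|\sigma'|^2\big)+O(\delta),\qquad \nabla^2_{v,v}T=-R(T,v)v+O(\delta)|v|^2 .
\end{equation}

\noindent\textit{Step 2: holomorphic extension.} Let $U$ be the bundle of unit timelike vectors $e_0$ with $t:=g(e_0,T)\geq1$. Write $t=\coth r$ and $E=\cos\phi\,E_1+\sin\phi\,E_2$. The points of $U$, completed to orthonormal frames, are
\[
e_0=\frac{-\cosh r\,T+E}{\sinh r},\qquad e_1=\frac{-T+\cosh r\,E}{\sinh r},\qquad e_2=\partial_\phi E .
\]
Each fibre of $U$ is a hyperbolic plane, with metric $(dr^2+d\phi^2)/\sinh^2r$ and area element $dt\,d\phi$. Its ideal boundary $r=0$ is the fibre of $Y$. With $\zeta=\phi+ir$, the function $e^{i\zeta}$ maps it conformally onto the unit disc. We extend $w\in\cW$ to the fibrewise holomorphic function $\sum e^{-jr}w_j$, still called $w$. We extend $Xw$, whose modes are at least $1$, in the same way. Note that
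\[
\sinh r\,(e_1+ie_2)=\mathbf n(\zeta),\qquad \mathbf n(\zeta):=-T+\cos\zeta\,E_1+\sin\zeta\,E_2 .
\]

On the bundle of oriented orthonormal frames $(e_0,e_1,e_2)$, let $B_1,B_2$ be the standard horizontal fields of the Levi-Civita connection in the directions $e_1,e_2$. They preserve the natural measure. Put $L=B_1+iB_2$.

Parallel transport acts on the fibres of $U$ by isometries. Hence the horizontal lift of $v\in TM$ acts on fibrewise holomorphic functions as $v+\omega_v(\zeta)\partial_\zeta$. Here $\omega_v$ is a trigonometric polynomial of degree one, linear in $v$, whose coefficients are bounded for bounded $v$. At $r=0$ this formula gives the horizontal lift to the bundle of null directions. In particular $X=\mathbf n(\phi)+\omega_{\mathbf n(\phi)}(\phi)\partial_\phi$. By analytic continuation, in the frame above,
\begin{equation}\label{LX}
\sinh r\,Lw=Xw,\qquad \sinh r\,\bar Lw=\mathbf n(\bar\zeta)w+\omega_{\mathbf n(\bar\zeta)}(\zeta)\partial_\zeta w .
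\end{equation}

From now on, integrals over $U$ are taken against $e^{-t}\,dt\,d\phi\,d\mathrm{vol}_g$, normalized to have total mass one. The normalized volume of $g$ is uniformly comparable to a fixed volume on $M$. Since $\sinh^{-2}r=t^2-1$, \eqref{weights} and \eqref{LX} show that $\int|Lw|^2$ is comparable to $|Xw|_0^2$.\smallskip

\noindent\textit{Step 3: an integral identity.} For this measure the formal adjoint of $L$ is $L^\dagger=-\bar L+\bar Lt$. Hence
\[
L^\dagger L-LL^\dagger=-2i[B_1,B_2]-L\bar Lt .
\]
All quantities involved grow polynomially in $t$, so we may integrate by parts and take real parts:
\begin{equation}\label{id1}
\int|Lw|^2-\int|L^\dagger w|^2=\int 2\operatorname{Im}\big(\bar w\,[B_1,B_2]w\big)-\int|w|^2(B_1^2+B_2^2)t .
\end{equation}
On functions of $U$, the bracket $[B_1,B_2]$ acts as the vertical vector
\[
-R(e_1,e_2)e_0=\ric(e_0,e_1)\,e_2-\ric(e_0,e_2)\,e_1 .
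\]
As vertical vectors, $e_1=-\sinh r\,\partial_r$ and $e_2=\sinh r\,\partial_\phi$, so that $e_2w=ie_1w$. Let $\cR=\ric(e_0,e_0)$, and let $\nabla^v,\Delta^v$ be the gradient and Laplacian of the fibres. It follows that
\[
2\operatorname{Im}\big(\bar w\,[B_1,B_2]w\big)=\tfrac12\langle\nabla^v\cR,\nabla^v|w|^2\rangle .
\]

By \eqref{ricci}, $\cR=t^2-\frac12+\cR'$, where $\cR'$ is a quadratic form in $e_0$ with coefficients $O(\delta)$. Thus $\nabla^v\cR'$ and $\Delta^v\cR'$ are $O(\delta t^2)$, while $|\nabla^vt|^2=t^2-1$. After an integration by parts in the fibres, the contribution of $\cR'$ to \eqref{id1} is $O(\delta)\int t^3|w|^2$. Again by \eqref{ricci},
\begin{align*}
(B_1^2+B_2^2)t&=g\big(e_0,\nabla^2_{e_1,e_1}T+\nabla^2_{e_2,e_2}T\big)\\
&=-\ric(T,e_0)+O(\delta t^3)=\tfrac12t+O(\delta t^3).
\end{align*}
Therefore, with $\mathcal J=\int t(t^2-1)\partial_t|w|^2$,
\begin{equation}\label{id2}
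\int|Lw|^2-\int|L^\dagger w|^2\ge\mathcal J-\tfrac12\int t|w|^2-C\delta\int t^3|w|^2 .
\end{equation}

We evaluate $\mathcal J$ in two ways. Integration by parts in $t$ gives
\[
\mathcal J=\int(t^3-3t^2-t+1)|w|^2 .
\]
On the other hand $(t^2-1)\partial_t=-\partial_r$, and all modes of $w$ are at least $3$. So Parseval's identity gives $\mathcal J\ge6\int t|w|^2$. Taking the mean of the two,
\[
\mathcal J-\tfrac12\int t|w|^2\ge\tfrac12\int(t^3-3t^2+4t+1)|w|^2\ge\tfrac7{32}\int t^3|w|^2 .
\]
For small $\delta$, \eqref{id2} becomes
\begin{equation}\label{main}
\tfrac15\int t^3|w|^2+\int|L^\dagger w|^2\le\int|Lw|^2\le C|Xw|_0^2 .
\end{equation}

\noindent\textit{Step 4: conclusion.} The integral $\int t^3|w|^2$ is comparable to $\sum b_j\|w_j\|_{L^2}^2$, where $b_j=\int_1^\infty e^{-2jr}t^3e^{-t}dt$. We have $b_j\ge a_j$. Also $b_j/a_j\to\infty$, because the mass of the integral defining $a_j$ escapes to $t=\infty$. This gives the first and third inequalities of the lemma.

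For the second, work in the region $1\le r\le2$. There \eqref{main} bounds the $L^2$ norm of $\bar Lw=-L^\dagger w+(\bar Lt)w$ by $C|Xw|_0$. The $L^2$ norm of $\partial_\zeta w$ is at most $C|w|_0$, since $je^{-j}\le Cm_j^{-1}$. By \eqref{LX}, $\mathbf n(\bar\zeta)w$ is bounded in $L^2$ by $C|Xw|_0$ in this region.

Write locally $w_j=\hat w_je^{ij\phi}$ and $E_\pm=\frac12(E_1\mp iE_2)$. The coefficient of $e^{ij\phi}$ in $\mathbf n(\bar\zeta)w$ is
\[
-e^{-jr}\,T\hat w_j+e^{-(j-2)r}\,E_+\hat w_{j-1}+e^{-(j+2)r}\,E_-\hat w_{j+1}.
\]
The three exponentials are linearly independent in $L^2([1,2])$. Hence $T\hat w_j$ and $E_\pm\hat w_j$ are bounded in $L^2$ by $C_j|Xw|_0$ for each $j$. Passing from $T,E_1,E_2$ to a fixed frame costs a factor $C\e^{-2}$.
\end{proof}

\subsection{The proof of Proposition \ref{propF}}

\textit{Step 1: finitely many modes.} Let $\cW_n\subset\cW$ consist of the functions with modes in $[3,n]$. These are the smooth sections of a vector bundle of finite rank over $M$. Let $(\cdot,\cdot)$ be the Hermitian product of $|\cdot|_0$. By Lemma \ref{carleman}, the form $(\cY w,\cY w')$ is coercive on the $H^1$ sections of that bundle. The Lax--Milgram lemma and elliptic regularity provide $w\in\cW_n$ such that $\psi=\cY w$ satisfies
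\begin{equation}\label{galerkin}
(\psi,\cY w')=\int_Y q\,\overline{w'}\qquad\text{for all }w'\in\cW_n .
\end{equation}
Taking $w'=w$ gives $|w|_0+|\psi|_0\le C\|q\|_0$.\smallskip

\noindent\textit{Step 2: estimates uniform in $n$.} Let $D$ range over a fixed frame of $Y$ made of rotation invariant vector fields, and let $D^I$ denote a product of such fields. These operators and their $L^2$-adjoints $D^{I*}$ preserve each Fourier mode. So they preserve $\cW_n$, and $D^{I*}$ is also the adjoint of $D^I$ for $(\cdot,\cdot)$. The norm $|w|_s$ is equivalent to $\sum_{|I|\le s}|D^Iw|_0$.

In this frame the coefficients of $\cY$ have degree at most $2$, and their $C^{s+1}$ norms are at most $C_sc_s$, where $c_s=1+\|A\|_{C^{s+2}}$. In particular they are bounded in $C^1$. For $|I|\le s$, the Leibniz rule and interpolation give
\begin{equation}\label{comm}
\begin{aligned}
\big|[\cY,D^I]w\big|_0&\le C_s\big(|w|_s+c_s|w|_0\big),\\
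\big|[\cY,D^{I*}]^\sharp\psi\big|_0&\le C_s\big(|\psi|_s+c_s|\psi|_0\big),
\end{aligned}
\end{equation}
where $\sharp$ is the adjoint for $(\cdot,\cdot)$. For the second line, note that if $h$ has the single mode $k$, then multiplication by $h$ has as adjoint multiplication by $\bar h$ followed by the Fourier multiplier $m_j^2/m_{j+k}^2$. This multiplier is bounded and commutes with every $D$.

Use $w'=D^{I*}D^Iw$ in \eqref{galerkin}. This yields
\[
|D^I\psi|_0^2=\int_Y D^Iq\,\overline{D^Iw}-\big(D^I\psi,[\cY,D^I]w\big)-\big([\cY,D^{I*}]^\sharp\psi,D^Iw\big).
\]
Put $M_s=\|q\|_s+c_s\|q\|_0$. Summing over $|I|\le s$ and using \eqref{comm} and Step 1, we obtain
\begin{equation}\label{est1}
|\psi|_s\le C_s\big(|w|_s+M_s\big).
\end{equation}

Next let $w'\in\cW$ and $\kappa>0$. Apply the third inequality of Lemma \ref{carleman} to $Dw'$ and the second to $w'$. We get
\[
|Dw'|_0\le\kappa|\cY Dw'|_0+C_\kappa\e^{-2}|\cY w'|_0 .
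\]
Take $w'=D^Iw$ with $|I|\le s-1$, and use \eqref{comm}:
\[
|w|_s\le\kappa C_s\big(|\psi|_s+|w|_s\big)+C_{s,\kappa}\,\e^{-2}\big(|\psi|_{s-1}+|w|_{s-1}+M_s\big).
\]
Insert \eqref{est1} and choose $\kappa$ small in terms of $s$ alone. The first term on the right is then absorbed. Repeating the argument at the lower orders, with the same right-hand side $M_s$, would be enough for a polynomial bound. For the stated exponent, observe that the terms $c_s|w|_0$ and $c_s|\psi|_0$ in \eqref{comm} are only needed with $c_{|I|}$. So the term multiplied by $\e^{-2}$ contains $M_{s-1}$ rather than $M_s$, and
\[
|w|_s+|\psi|_s\le C_sM_s+C_s\e^{-2}\big(|w|_{s-1}+|\psi|_{s-1}+M_{s-1}\big).
\]
By induction, $|w|_s+|\psi|_s\le C_s\e^{-2s}M_s$.\smallskip

\noindent\textit{Step 3: the solution.} Let $n\to\infty$. A subsequence of the functions $\psi$ converges weakly in every norm $|\cdot|_s$. The limit, still called $\psi$, has modes at least $1$, obeys the same bounds, and satisfies \eqref{galerkin} for all $w'\in\cW$. Put $u^+=\sum m_j^{-2}\psi_j$. Then $\|u^+\|_s=|\psi|_s$ and
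\[
\int_Y u^+\,\overline{\cY w'}=\int_Y q\,\overline{w'}\qquad\text{for all }w'\in\cW.
\]
So $(X+\mu)u^+$ and $q$ have the same modes $j\ge3$. The function $(X+\mu)\overline{u^+}$ has only modes $j\le1$. Hence, for $u=u^++\overline{u^+}$, the real function $(X+\mu)u-q$ has no modes $j\ge3$, and thus none with $j\le-3$. \qed\smallskip

This completes the proof of Lemma \ref{lemE}. For the solution found there we have $\|A\|_{C^2}\le C\e$, so \eqref{ricci} gives Theorem \ref{thA}(c). Parts (a) and (b) follow from Lemma \ref{lemD}.

\section{Some applications}

\subsection{Closed null geodesics}
The construction identifies the null geodesic flow, and this allows us to remove all its closed orbits.

\begin{corollary}
Every closed orientable three-manifold carries a metric satisfying (a), (b), (c) of Theorem \ref{thA} and having no closed null geodesic.
\end{corollary}

\begin{proof}
By the Lutz--Martinet theorem we may take $\xi$ trivial as a bundle, so that $Y=M\times S^1$ and $\varpi=d\phi$. For small $\e$ the map $\Phi_z$ is $C^1$-close to the identity, hence a diffeomorphism. Since $\Phi_z^*\Theta=e^f\theta$, it sends the orbits of $X$ to the leaves of the kernel of $\Theta\wedge d\Theta$. That kernel is spanned by $\partial_\phi-\frac12\e^2T^\circ$. So a closed null geodesic exists only if an integer multiple of $\pi\e^2$ is a period of the Reeb flow.

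The pairs consisting of a periodic point and one of its periods form an analytic subset of $M\times\R$. By the first variation of $\int\alpha$, the period is constant on each of its countably many components. Thus only countably many values of $\e$ have to be avoided.
\end{proof}

\subsection{Bundles with compact structure group}

\begin{corollary}
The total space of a principal bundle with compact structure group over a closed orientable three-manifold admits a complete Lorentzian metric.
\end{corollary}

\begin{proof}
Use $g$ on the horizontal spaces of a connection and a fixed bi-invariant Riemannian metric on the fibres. The vertical speed of a geodesic is constant. Its projection $c$ satisfies $\nabla_{\dot c}\dot c=\mathcal F\dot c$, where $\mathcal F$ is $g$-skew and bounded in terms of that speed. So $g(\dot c,\dot c)$ is constant, and \eqref{bracket} gives $|\dot\cI|\le C'(1+\cI)$ along $c$. Hence the velocity cannot blow up in finite time.
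\end{proof}

\begin{remark}
We do not treat non-orientable three-manifolds, which carry no contact structure, or classes that are not time-orientable. Nor does the method extend to arbitrary manifolds of dimension $n\ge4$. The space of light rays has dimension $2n-3$, so prescribing the null geodesic flow is then an overdetermined problem for the metric.
\end{remark}

\part{Nonexistence of complete metrics under a causality condition}

If $M$ fibres over the circle, the most obvious Lorentzian metrics on it are those with spacelike fibres. We show that these are often all incomplete.

\section{Nonexistence of complete metrics with spacelike fibres}

Let $\Sigma$ be a closed connected Riemannian manifold and $o$ a point of its universal cover. The \emph{stable length} of $h\in\pi_1(\Sigma)$ is $\ell(h)=\lim_k d(o,h^ko)/k$. We say that a diffeomorphism $\varphi$ of $\Sigma$ has \emph{exponential growth} if $\ell(\varphi_*^nh)\ge ce^{\kappa n}$ for some $h$, some $c,\kappa>0$ and all $n\ge0$. This does not depend on the metric.

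\begin{theoremA}\label{thG}
Let $(M,g)$ be a closed Lorentzian manifold which fibres over the circle with connected spacelike fibres. If the monodromy has exponential growth, then $g$ has an incomplete null geodesic.
\end{theoremA}

\begin{proof}
The infinite cyclic cover is $\Sigma\times\R$, with metric $-\mathsf N^2dt^2+g_t$ and deck transformation $(x,t)\mapsto(\varphi(x),t+1)$. It is globally hyperbolic, and so is its universal cover. Along a future directed null geodesic, let $p_t$ be the restriction of its momentum to the slice at time $t$, measured with $g_t$. Let $\Lambda_n$ be the maximum of $|p_n|/|p_0|$ over all such geodesics.

For $x$ in the universal cover $\tilde\Sigma$, let $D(x)$ be the $g_0$-distance from $o$ to the set of points $x'$ such that $(x',0)$ is in the causal past of $(x,n)$. The function $D$ is lower semicontinuous. It differs from $d_{g_0}(o,\cdot)$ by a bounded amount, because light has bounded speed on $\Sigma\times[0,n]$.

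We claim that $D$ is $\Lambda_n$-Lipschitz for $g_n$. It suffices to bound its upper Dini derivative in a direction $w\in T_x\tilde\Sigma$ by $\Lambda_n|w|$. Let $x'$ realize $D(x)$. If $(x',0)$ is in the chronological past of $(x,n)$, then $D\le D(x)$ near $x$ and we are done. Otherwise the two points are joined by a null geodesic $c$. Given $\epsilon>0$, choose $w'\in T_{x'}\tilde\Sigma$ with
\[
p_0(w')=p_n(w)+\epsilon,\qquad |w'|\le(|p_n||w|+\epsilon)/|p_0| .
\]
There is a vector field $J$ along $c$, with end values $w'$ and $w$, such that $g(J,\dot c)$ has negative derivative. Varying $c$ in the direction $J$, with endpoints in the two slices, produces timelike curves for small positive values of the parameter. So the Dini derivative is at most $|w'|$. Letting $\epsilon\to0$ proves the claim.

It follows that the stable lengths satisfy $\ell_{g_0}\le\Lambda_n\ell_{g_n}$. Since $\ell_{g_n}(\varphi_*^nh)=\ell_{g_0}(h)$, we get $\Lambda_n\ge c'e^{\kappa n}$.

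Now consider the first return map of the null geodesics, acting on the compact space of future null directions over a fibre. The Birkhoff sums of the continuous function $\log(|p_1|/|p_0|)$ have maximum $\log\Lambda_n$. A limit of the empirical measures along maximizing orbit segments is an invariant probability measure for which this function has mean at least $\kappa$. By the ergodic theorem, some null geodesic satisfies $|p_n|\ge e^{\kappa n/2}$ for all large $n$. The affine time it spends between the slices $n$ and $n+1$ is at most $C/|p_n|$. These times are summable, so the geodesic is incomplete.
\end{proof}

\begin{example}
Let $M$ be a closed orientable hyperbolic three-manifold fibring over the circle. Its monodromy is pseudo-Anosov, and hence has exponential growth, \cite{FLP}. By Theorem \ref{thG}, no metric with spacelike fibres is complete. By Theorem \ref{thA}, every such metric is homotopic to a complete one.
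\end{example}

\end{document}
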